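\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}

\newcommand{\A}{\mathfrak{A}}
\newcommand{\bb}{\mathfrak{b}(\omega_1)}
\newcommand{\non}{\mathrm{non}(\mathcal{M})}
\newcommand{\cf}{\mathrm{cf}}
\newcommand{\cof}{\mathrm{cof}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\ot}{\mathrm{ot}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\add}{\mathrm{Add}}
\newcommand{\restrict}{\upharpoonright}

\begin{document}

\title{The $\omega_2$-Suslin Hypothesis without the Continuum Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
	We prove that $\Box_{\omega_1}$ implies the existence of an $\omega_2$-Suslin tree provided that
	$2^\omega \le \omega_2$, or merely that some set of at most $\omega_2$ reals is non-meager.
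	Under either assumption, the $\omega_2$-Suslin hypothesis therefore requires a Mahlo cardinal.
	With no assumption on the reals, we prove that the $\omega_2$-Suslin hypothesis together with
	$\bb = \omega_2$ is equiconsistent with a weakly compact cardinal.
\end{abstract}

\maketitle

Gilton and Krueger \cite{GK} obtained from a Mahlo cardinal a model with an $\omega_2$-Aronszajn tree in
which stationary reflection holds at $\omega_2$ and approachability fails, answering a question from \cite{eight}.
The large cardinal strength of the compactness properties involved there is now well understood.
The same is not true of the $\omega_2$-Suslin hypothesis, for which it is not known whether any large cardinal is needed.
This hypothesis follows from the tree property, so a weakly compact cardinal suffices by work of Mitchell \cite{mitchell}.
From the same assumption Laver and Shelah \cite{LS} obtained it together with \textsf{CH}, and
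Asper\'o and Golshani \cite{AG} have announced a model with \textsf{GCH}.

Every lower bound in the literature known to us assumes either \textsf{CH} or $2^{\omega_1} = \omega_2$.
Suppose that the $\omega_2$-Suslin hypothesis holds.
If $2^{\omega_1} = \omega_2$, then $\omega_2$ is Mahlo in $L$ by theorems of Jensen \cite{jensen} and Shelah \cite{diamonds}.
If \textsf{CH} holds as well, then $\omega_2$ is weakly compact in $L$ by a theorem of Rinot \cite{rinot},
which improved a bound of Gregory \cite{gregory}.
From \textsf{CH} alone, Shelah and Stanley \cite{SS} showed that $\omega_2$ is inaccessible in $L$, and from
$\Diamond$, Lambie-Hanson and Rinot \cite{LHR} showed that it is Mahlo in $L$.

In this article we obtain lower bounds which use neither assumption.
We prove that there is an $\omega_2$-Suslin tree in each of the following situations:
\begin{itemize}
	\item $\Box_{\omega_1}$ holds and $\non \le \omega_2$;
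	\item $\Box(\omega_2)$ holds and $\bb = \omega_2$.
\end{itemize}
The condition $\non \le \omega_2$ follows from $2^\omega \le \omega_2$, whatever the value of $2^{\omega_1}$.
It also holds after adding uncountably many Cohen reals to any model.
The condition $\bb = \omega_2$ follows from $2^{\omega_1} = \omega_2$ and is preserved by c.c.c.\ forcing.
So each of the lower bounds quoted above is a special case of our results.
We do not settle the problem in \textsf{ZFC}.
What remains is the case in which $\non$ and $\bb$ both exceed $\omega_2$.

Let us recall the notions involved.
An \emph{$\omega_2$-Suslin tree} is a tree of height $\omega_2$ which has no chain and no antichain of size $\omega_2$.
The \emph{$\omega_2$-Suslin hypothesis} says that no such tree exists.
We write $\non$ for the least size of a non-meager set of reals, and $\bb$ for the least size of a family
of functions from $\omega_1$ to $\omega_1$ which is unbounded under eventual domination.
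Note that $\omega_2 \le \bb \le 2^{\omega_1}$.

For a closed set of ordinals $C$, let $\lim(C)$ be the set of members of $C$ which are limit points of $C$,
and let $C(i)$ be the $i$-th member of $C$.
Consider a sequence $\langle C_\delta : \delta < \omega_2 \text{ limit} \rangle$ in which each $C_\delta$ is club in $\delta$
and $C_\theta = C_\delta \cap \theta$ for all $\theta \in \lim(C_\delta)$.
It witnesses $\Box_{\omega_1}$ if each $C_\delta$ has order type at most $\omega_1$.
It witnesses $\Box(\omega_2)$ if there is no club $D \subseteq \omega_2$ with $D \cap \theta = C_\theta$ for all $\theta \in \lim(D)$.
The first principle implies the second.
If $\Box_{\omega_1}$ fails then $\omega_2$ is Mahlo in $L$ \cite{jensen}, and if $\Box(\omega_2)$ fails then
$\omega_2$ is weakly compact in $L$ \cite{todorcevic}.

Under our hypotheses there may be too many subsets of $\omega_1$ to guess antichains, and too many reals to
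count the countable configurations in a tree.
Instead we build many trees and show that they cannot all fail to be Suslin.
Several of the ingredients are borrowed.
The way the trees are built is due to Jensen, and our presentation is close to that of Brodsky and Rinot \cite{BR}.
The idea of steering infinitely many branches at once, in order that one of them should meet a given antichain,
comes from the super-Suslin trees of \cite{SS}.
The $\omega$-step recursion in Section 2 is modeled on Shelah's proofs of club guessing \cite{card}.
The comparison of two countable models at the first ordinals where they differ was suggested by his work on
non-uniformization at $\omega_2$ \cite[Appendix]{pif}.
Other debts are noted where they occur.

Section 1 describes a general construction of trees and two ways of guiding it.
Section 2 contains the proofs of the two theorems.
In Section 3 we derive consequences for consistency strength and for models with a large continuum, including those of \cite{GK}.

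\section{Guided Trees}

For each $\alpha < \omega_2$, fix once and for all a surjection $e_\alpha : \omega_1 \to \alpha + 1$.

\begin{definition}
	A \emph{coherent system} is a sequence $\langle \mathcal C_\delta : \delta < \omega_2 \text{ limit} \rangle$ satisfying:
	\begin{enumerate}
		\item $\mathcal C_\delta$ is a non-empty countable set of club subsets of $\delta$;
		\item if $C \in \mathcal C_\delta$ and $\theta \in \lim(C)$, then $C \cap \theta \in \mathcal C_\theta$.
	\end{enumerate}
	A \emph{guide} is any function $\Gamma : \omega_2 \times \omega_2 \to \omega_2$.
\end{definition}

Given a coherent system and a guide $\Gamma$, we build a downwards closed tree $T \subseteq {}^{<\omega_2}\omega_1$,
which we call the \emph{guided tree}.
Each level $T_\alpha$ will have size at most $\omega_1$, and each node will have extensions on all higher levels.
As soon as $T_\alpha$ is defined, we choose an injection of it into the interval $[\omega_1 \cdot \alpha, \omega_1 \cdot (\alpha+1))$.
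The union of these injections is denoted by $\pi$, and $\pi(t)$ is the \emph{code} of $t$.

Let $T_0 := \{ \emptyset \}$ and $T_{\alpha+1} := \{ t^\frown \nu : t \in T_\alpha, \ \nu < \omega_1 \}$.
Suppose that $\delta$ is a limit ordinal and the levels below $\delta$ have been built.
Consider $C \in \mathcal C_\delta$ and a node $u$ with $\hgt(u) < \delta$.
We define an increasing sequence of nodes $t_\beta \in T_\beta$ above $u$, indexed by the ordinals $\beta \in C$ greater than $\hgt(u)$.

Assume first that $\beta \notin \lim(C)$.
Let $y$ be the preceding term of the sequence, or $u$ if there is none.
If some node of height less than $\beta$ extends $y$ and has code $\Gamma(\beta,\pi(u))$, let $a$ be that node.
Otherwise let $a := y$.
Let $t_\beta$ be the extension of $a$ in $T_\beta$ with the least code.
If $\beta \in \lim(C)$, let $t_\beta$ be the union of the earlier terms.

Let $b(C,u)$ be the union of the whole sequence, and define
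$$
T_\delta := \{ b(C,u) : C \in \mathcal C_\delta, \ \hgt(u) < \delta \}.
$$
When $\beta \in \lim(C)$, the terms before $t_\beta$ are exactly those which were defined at stage $\beta$ from $C \cap \beta$ and $u$.
Hence $t_\beta = b(C \cap \beta,u)$ does belong to $T_\beta$, and the recursion never breaks down.
The next lemma can be read off from the construction.

\begin{lemma}\label{branches}
	Let $C \in \mathcal C_\delta$, $u \in T$, and $\alpha \in C$, where $\hgt(u) < \alpha$.
	\begin{enumerate}
		\item The node $b(C,u) \restrict \alpha$ depends only on $u$ and $C \cap (\alpha+1)$.
		If $\alpha \in \lim(C)$, then it is equal to $b(C \cap \alpha,u)$.
		\item Let $\beta$ be the next member of $C$ after $\alpha$.
		If $a \in T$ extends $b(C,u) \restrict \alpha$, $\hgt(a) < \beta$, and $\Gamma(\beta,\pi(u)) = \pi(a)$, then $a \subseteq b(C,u)$.
	\end{enumerate}
\end{lemma}

A set $O \subseteq T$ is \emph{dense open} if it is upwards closed and every node has an extension in $O$.
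We will use the $\omega_2$-Suslin hypothesis only through the following consequence.

\begin{lemma}\label{open}
	Assume the $\omega_2$-Suslin hypothesis.
	Then every guided tree $T$ has a dense open subset $O$ such that $T_\alpha \setminus O$ is uncountable whenever $0 < \alpha < \omega_2$.
\end{lemma}

\begin{proof}
	Consider $\nu < \omega_1$.
	The tree of extensions of $\langle \nu \rangle$ has height $\omega_2$, so it has a chain or an antichain of size $\omega_2$.
	Since every node splits, such a chain gives rise to such an antichain.
	So this tree has a maximal antichain $A_\nu$ of size $\omega_2$.
	Let $O$ be the set of nodes which extend a member of some $A_\nu$.
	By maximality, $O$ is dense open.
	Given $\alpha > 0$, each $A_\nu$ has a member $a$ of height greater than $\alpha$.
	Then $a \restrict \alpha$ extends $\langle \nu \rangle$ and is not in $O$.
\end{proof}

Our guides come from the next two propositions.
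The proof of the first adapts an argument of Bartoszy\'nski \cite{bart}.

\begin{proposition}\label{sigma}
	Assume that $\non \le \omega_2$.
	Then one can assign to each countable set $X \subseteq \omega_2$ a function $\sigma_X : \omega_2 \to \omega_2$ in such a way that the following holds.
	For every infinite function $p \subseteq \omega_2 \times \omega_2$ there is $\eta < \omega_2$ such that
	$\sigma_X \cap p \ne \emptyset$ whenever $\eta \in X$.
\end{proposition}

\begin{proof}
	Let $\mathcal Y$ be the family of infinite sets of the form $e_\alpha[i]$, where $\alpha < \omega_2$ and $i < \omega_1$.
	This family has size $\omega_2$, and every countable subset of $\omega_2$ is contained in one of its members.
	For $Y \in \mathcal Y$, let $P_Y$ be the set of sequences $\langle q_l : l < \omega \rangle$ in which each
	$q_l \subseteq Y \times Y$ is a function of size $(l+1)^2$.
	As a product of countably infinite discrete spaces, $P_Y$ is homeomorphic to the Baire space.
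	So we can fix a list $\langle q^\eta : \eta < \omega_2 \rangle$ of members of $\bigcup_Y P_Y$ which includes a non-meager subset of each $P_Y$.

	Let $\sigma_\emptyset$ be arbitrary.
	Given a non-empty countable set $X$, write $X = \{ \eta_k : k < \omega \}$.
	Order the pairs $(l,k)$ with $k \le l < \omega$ lexicographically.
	Fewer than $(l+1)^2$ pairs precede $(l,k)$, so we can choose pairwise distinct points $x_{l,k} \in \dom(q_l^{\eta_k})$.
	Let $\sigma_X(x_{l,k}) := q_l^{\eta_k}(x_{l,k})$, and let $\sigma_X$ be zero elsewhere.

	Now consider $p$.
	We may assume that $p$ is countable, so $p \subseteq Y \times Y$ for some $Y \in \mathcal Y$.
	The sequences in $P_Y$ which satisfy $q_l \subseteq p$ for infinitely many $l$ form a dense $G_\delta$ set.
	Hence some $q^\eta$ is such a sequence.
	Suppose that $\eta \in X$, say $\eta = \eta_k$.
	Choose $l \ge k$ with $q^\eta_l \subseteq p$.
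	Then $\sigma_X$ and $p$ agree at $x_{l,k}$.
\end{proof}

The second proposition is a relative of the colorings studied by Inamdar and Rinot \cite{IR}, and its first step is a
counting argument of the kind used by Hyttinen \cite{hyttinen}.
We need the following theorem of Moore \cite{moore}.
There is a function $o$, defined on pairs $\xi < x$ of countable ordinals, such that for all uncountable $Y, U \subseteq \omega_1$
and all $k < \omega_1$, there are $\xi \in Y$ and $x \in U$ with $\xi < x$ and $o(\xi,x) = k$.

\begin{proposition}\label{luzin}
	Assume that $\bb = \omega_2$.
	Then there are functions $r_\beta : \omega_1 \to \omega_2$, for $\beta < \omega_2$, with the following property.
	If $Z \subseteq \omega_1$ is uncountable and $p : Z \to \omega_2$, then $r_\beta \cap p \ne \emptyset$ for all large enough $\beta < \omega_2$.
\end{proposition}

\begin{proof}
	Fix an unbounded sequence $\langle h_\beta : \beta < \omega_2 \rangle$ of functions from $\omega_1$ to $\omega_1$
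	which is increasing under eventual domination.
	Let $g_\beta(\xi)$ be the least ordinal above $\xi$ which is closed under $h_\beta$.
	Then $g_\beta$ is non-decreasing and dominates $h_\beta$.
	So $\{ g_\beta : \beta \in B \}$ is unbounded for every cofinal $B \subseteq \omega_2$.
	Observe also that
	$$
	\xi_0 \le \xi < g_\beta(\xi_0) \quad \text{implies} \quad g_\beta(\xi) = g_\beta(\xi_0). \eqno{(*)}
	$$

	For each non-zero $x < \omega_1$, fix a surjection $s_x : \omega \to x$.
	Let $\langle f_\eta : \eta < \omega_2 \rangle$ list all functions of the form
	$\xi \mapsto e_\alpha(s_{g_\beta(\xi)}(n))$, where $\alpha, \beta < \omega_2$ and $n < \omega$.
	We claim that every $p : Z \to \omega_2$ as in the statement agrees with some $f_\eta$ on an uncountable set.
	Choose $\alpha$ above the range of $p$, and $H : Z \to \omega_1$ with $e_\alpha \circ H = p$.
	For some $\beta$, there are uncountably many $\zeta$ with $g_\beta(\zeta) > H(\min(Z \setminus \zeta))$.
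	As $g_\beta$ is non-decreasing, $g_\beta(\xi) > H(\xi)$ for uncountably many $\xi \in Z$.
	For uncountably many of these $\xi$, a single $n$ satisfies $s_{g_\beta(\xi)}(n) = H(\xi)$.
	This proves the claim.

	Define $r_\beta(\xi) := f_\eta(\xi)$, where $\eta := e_\beta(o(\xi,g_\beta(\xi)))$.
	Suppose for a contradiction that $r_\beta \cap p = \emptyset$ for all $\beta$ in a cofinal set $B \subseteq \omega_2$.
	Fix $\eta$ and an uncountable $Y \subseteq Z$ on which $f_\eta$ and $p$ agree.
	By shrinking $B$, we may assume that there is $k < \omega_1$ with $e_\beta(k) = \eta$ for all $\beta \in B$.
	Since $\{ g_\beta : \beta \in B \}$ is unbounded, there is $\xi_0$ for which $U := \{ g_\beta(\xi_0) : \beta \in B \}$ is uncountable.
	By Moore's theorem, fix $\xi \in Y \setminus \xi_0$ and $\beta \in B$ such that $\xi < g_\beta(\xi_0)$ and $o(\xi,g_\beta(\xi_0)) = k$.
	By $(*)$, $o(\xi,g_\beta(\xi)) = k$.
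	Therefore $r_\beta(\xi) = f_\eta(\xi) = p(\xi)$, which is a contradiction.
\end{proof}

\section{The main result}

In this section we prove the following two theorems.

\begin{thm}\label{main}
	Assume that $\Box_{\omega_1}$ holds and $\non \le \omega_2$.
	Then there exists an $\omega_2$-Suslin tree.
\end{thm}

\begin{thm}\label{second}
	Assume that $\Box(\omega_2)$ holds and $\bb = \omega_2$.
	Then there exists an $\omega_2$-Suslin tree.
\end{thm}

The argument has two parts.
The first proves Theorem \ref{second}.
As $\Box_{\omega_1}$ implies $\Box(\omega_2)$, this reduces Theorem \ref{main} to the case that $\bb > \omega_2$,
which is treated in the second part by a different method.
In both parts we assume the $\omega_2$-Suslin hypothesis and derive a contradiction.

\bigskip

For the first part, assume that $\Box(\omega_2)$ holds and $\bb = \omega_2$.
Lambie-Hanson and L\"ucke \cite{LHL} proved that $\Box(\omega_2)$ implies the indexed square principle
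$\Box^{\mathrm{ind}}(\omega_2,\omega)$.
This means that there are natural numbers $k(\delta)$ and sets $C_{\delta,m}$, for limit ordinals $\delta < \omega_2$
and $k(\delta) \le m < \omega$, satisfying:
\begin{enumerate}
	\item[(a)] $C_{\delta,m}$ is club in $\delta$, and $C_{\delta,m} \subseteq C_{\delta,m+1}$;
	\item[(b)] if $\theta \in \lim(C_{\delta,m})$, then $k(\theta) \le m$ and $C_{\theta,m} = C_{\delta,m} \cap \theta$;
	\item[(c)] if $\theta < \delta$ are limit ordinals, then $\theta \in \lim(C_{\delta,m})$ for all large enough $m$;
	\item[(d)] there is no club $D \subseteq \omega_2$ such that for every $\theta \in \lim(D)$, $D \cap \theta$ is one of the sets $C_{\theta,m}$.
\end{enumerate}

Fix $\langle r_\beta : \beta < \omega_2 \rangle$ as in Proposition \ref{luzin}.
For $\xi < \omega_1$ and $n < \omega$, let $T^{\xi,n}$ be the guided tree determined by the coherent system
$$
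\mathcal C_\delta := \{ C_{\delta,m} : m \ge \max \{ n, k(\delta) \} \}
$$
and the guide $\Gamma(\beta,x) := r_\beta(\xi)$.
Fix $O^{\xi,n} \subseteq T^{\xi,n}$ as in Lemma \ref{open}.

A \emph{track} is a triple $w = (\xi,n,u)$ with $u \in T^{\xi,n}$.
We call $\xi$ the \emph{index} of $w$ and $\hgt(u)$ the \emph{height} of $w$.
For a limit ordinal $\delta > \hgt(u)$ and $m \ge \max \{ n, k(\delta) \}$, let $w(\delta,m)$ be the node $b(C_{\delta,m},u)$ of $T^{\xi,n}$.
We say that $w$ \emph{survives} $(\delta,m)$ if $w(\delta,m)$ is defined and is not in $O^{\xi,n}$.
Suppose that $w(\delta,m)$ is defined and $\theta \in \lim(C_{\delta,m})$ is above the height of $w$.
Then by (b) and Lemma \ref{branches}(1), $w(\theta,m)$ is an initial segment of $w(\delta,m)$.
In particular, if $w$ survives $(\delta,m)$ then it survives $(\theta,m)$.

\begin{lemma}\label{exist}
	There is $\alpha^* < \omega_2$ such that for every limit ordinal $\theta$ with $\alpha^* < \theta < \omega_2$ and every $\xi < \omega_1$,
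	there are infinitely many $m$ for which some track with index $\xi$ and height less than $\alpha^*$ survives $(\theta,m)$.
\end{lemma}

\begin{proof}
	Fix $\xi$, and consider $\delta \in \omega_2 \cap \cof(\omega_1)$.
	For each $n$, level $\delta$ of $T^{\xi,n}$ has a node outside of $O^{\xi,n}$.
	So some track with index $\xi$ survives $(\delta,m)$ for some $m \ge n$.
	The heights of these countably many tracks are bounded below $\delta$.
	By Fodor's lemma, a single strict bound $\alpha_\xi$ works for unboundedly many $\delta$.
	Given a limit ordinal $\theta > \alpha_\xi$, choose such a $\delta$ above $\theta$.
	By (c), $\theta \in \lim(C_{\delta,m})$ for all large enough $m$.
	So for infinitely many $m$, a track with index $\xi$ and height less than $\alpha_\xi$ survives $(\theta,m)$.
	Let $\alpha^* := \sup \{ \alpha_\xi : \xi < \omega_1 \}$.
\end{proof}

Let $W$ be the set of all tracks of height less than $\alpha^*$, so that $|W| = \omega_1$.
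The proof of the next lemma resembles the familiar argument that a tree with an ascent path is not special (see \cite{SS2}).

\begin{lemma}\label{forever}
	There is a limit ordinal $\theta^*$ with $\alpha^* < \theta^* < \omega_2$ such that for every limit ordinal $\delta$
	with $\theta^* < \delta < \omega_2$, the following holds for all large enough $m$:
	every $w \in W$ which survives $(\theta^*,m)$ also survives $(\delta,m)$.
\end{lemma}

\begin{proof}
	Suppose not.
	Then we can choose for each $\zeta < \omega_2$ limit ordinals $\theta_\zeta < \delta_\zeta$ above $\alpha^*$,
	an infinite set $I_\zeta \subseteq \omega$, and tracks $w_{\zeta,m} \in W$ for $m \in I_\zeta$,
	so that $w_{\zeta,m}$ survives $(\theta_\zeta,m)$ but not $(\delta_\zeta,m)$.
	We can also arrange that $\delta_\zeta < \theta_{\zeta'}$ whenever $\zeta < \zeta'$.

	Write $W$ as an increasing union of $\omega_1$ countable sets.
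	For one of these sets $W_0$, there is $J \subseteq \omega_2$ of size $\omega_1$ such that
	$w_{\zeta,m} \in W_0$ for all $\zeta \in J$ and $m \in I_\zeta$.
	Fix a limit ordinal $\delta < \omega_2$ above $\delta_\zeta$ for all $\zeta \in J$.
	By (c), for each $\zeta \in J$ there is $m_\zeta \in I_\zeta$ such that $\theta_\zeta$ and $\delta_\zeta$ are in $\lim(C_{\delta,m_\zeta})$.
	As $W_0$ is countable, there are $\zeta < \zeta'$ in $J$, $m$, and $w$ such that
	$m_\zeta = m_{\zeta'} = m$ and $w_{\zeta,m} = w_{\zeta',m} = w$.
	Now $w(\delta_\zeta,m)$ and $w(\theta_{\zeta'},m)$ are both initial segments of $w(\delta,m)$, and the first is the shorter.
	Since $w$ survives $(\theta_{\zeta'},m)$, it survives $(\delta_\zeta,m)$.
	This is a contradiction.
\end{proof}

For each $m$, let $Z_m$ be the set of $\xi < \omega_1$ such that some track in $W$ with index $\xi$ survives $(\theta^*,m)$.
For $\xi \in Z_m$, fix such a track $w_{\xi,m}$.
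By Lemma \ref{exist}, each $\xi$ belongs to infinitely many of the sets $Z_m$.
Consequently the set $I := \{ m : Z_m \text{ is uncountable} \}$ is infinite.

For $m \in I$, an \emph{$m$-stem} is a set of the form $c = C_{\delta,m} \cap (\alpha+1)$, where $\alpha \in C_{\delta,m}$ and $\alpha \ge \theta^*$.
By (b), an $m$-stem with maximum $\alpha$ is either finite, or is the union of a finite set with $C_{\theta,m}$ for some $\theta \le \alpha$.
So there are at most $\omega_1$ such stems for each $\alpha$.

Consider an $m$-stem $c = C_{\delta,m} \cap (\alpha+1)$ and $\xi \in Z_m$, and write $w_{\xi,m} = (\xi,n,u)$.
By Lemma \ref{branches}(1), the node $w_{\xi,m}(\delta,m) \restrict \alpha$ depends only on $m$, $c$, and $\xi$.
Choose an extension $a_{m,c,\xi}$ of this node in $O^{\xi,n}$, and let $p_{m,c}(\xi)$ be its code in $T^{\xi,n}$.
This defines a function $p_{m,c} : Z_m \to \omega_2$.
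By the choice of the functions $r_\beta$, there is $\beta_{m,c} < \omega_2$, greater than the heights of all of the nodes $a_{m,c,\xi}$,
such that $r_\beta \cap p_{m,c} \ne \emptyset$ for all $\beta \ge \beta_{m,c}$.
Fix a club $E \subseteq \omega_2$ of ordinals above $\theta^*$ such that $\beta_{m,c} < \epsilon$ whenever
$\epsilon \in E$, $m \in I$, and $c$ is an $m$-stem with $\max(c) < \epsilon$.

We claim that there is a limit ordinal $\delta$ such that $E \cap \delta \not\subseteq C_{\delta,m}$ for all $m \ge k(\delta)$.
Otherwise, a single $m$ satisfies $E \cap \delta \subseteq C_{\delta,m}$ for unboundedly many $\delta$.
By (b), it follows that $C_{\theta,m}$ is defined and equal to $C_{\theta',m} \cap \theta$ for all $\theta < \theta'$ in $\lim(E)$.
The union of these sets is then a club which contradicts (d).

Fix such a $\delta$, and note that $\delta > \theta^*$.
Choose $m \in I$ large enough that $\theta^* \in C_{\delta,m}$ and the conclusion of Lemma \ref{forever} holds for $\delta$ and $m$.
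Fix $\epsilon \in (E \cap \delta) \setminus C_{\delta,m}$, and let $\alpha < \epsilon < \beta$ be the consecutive members of $C_{\delta,m}$ around it.
Then $c := C_{\delta,m} \cap (\alpha+1)$ is an $m$-stem and $\beta_{m,c} < \beta$.
So there is $\xi \in Z_m$ such that $r_\beta(\xi)$ is the code of $a_{m,c,\xi}$.
By Lemma \ref{branches}(2), $a_{m,c,\xi} \subseteq w_{\xi,m}(\delta,m)$.
Thus $w_{\xi,m}$ survives $(\theta^*,m)$ but not $(\delta,m)$, contrary to the choice of $m$.
Theorem \ref{second} is proved.

\bigskip

For the second part, assume that $\Box_{\omega_1}$ holds, $\non \le \omega_2$, and $\bb > \omega_2$.
Fix a $\Box_{\omega_1}$-sequence $\langle C_\delta : \delta < \omega_2 \text{ limit} \rangle$ and an assignment
$X \mapsto \sigma_X$ as in Proposition \ref{sigma}.
For $\beta \in \omega_2 \cap \cof(\omega)$, define the countable set
$$
X_\beta := \bigcup \{ e_\alpha[\ot(C_\beta)] : \alpha \in C_\beta \}.
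$$
Note that $X_\beta \subseteq \beta$.
For all other $\beta$, let $X_\beta := \emptyset$.
Every tree in this part will use the guide $\Gamma(\beta,x) := \sigma_{X_\beta}(x)$.

We use the assumption on $\bb$ in the following standard form.
For any $\omega_2$ club subsets of $\omega_1$, there is a club which is contained in each of them modulo a countable set.
To see this, take a function $g$ which eventually dominates $\xi \mapsto \min(K \setminus (\xi+1))$ for each of the given clubs $K$,
and consider the limit ordinals which are closed under $g$.

Let $\chi$ be a large regular cardinal.
Let $\A_0$ be the expansion of $(H(\chi),\in)$ by a well-ordering and by constants for the square sequence,
the sequence $\langle e_\alpha : \alpha < \omega_2 \rangle$, and the assignment $X \mapsto \sigma_X$.

\begin{lemma}\label{models}
	Let $M$ be a countable elementary substructure of $\A_0$, and let $i := M \cap \omega_1$.
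	\begin{enumerate}
		\item If $\alpha \in M \cap \omega_2$, then $M \cap (\alpha+1) = e_\alpha[i]$.
		\item If $\delta \in M \cap \omega_2$ has cofinality $\omega_1$, then
		$\sup(M \cap \delta) = C_\delta(i)$ and $M \cap \delta = X_{C_\delta(i)}$.
		\item Suppose that $\theta \notin M$ is a limit point of $M \cap \omega_2$, and $\delta$ is the least member of
		$M \cap \omega_2$ above $\theta$.
		Then $\cf(\delta) = \omega_1$, $\theta = C_\delta(i)$, and $\ot(C_\theta) = i$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	(1) holds by elementarity.
	For (2), $M \cap C_\delta = \{ C_\delta(i') : i' < i \}$ is cofinal in $M \cap \delta$.
	Since $i$ is a limit ordinal, its supremum is $\theta := C_\delta(i)$, and $M \cap C_\delta = C_\theta$ has order type $i$.
	Now apply (1) to the members of $C_\theta$.
	For (3), $M \cap \delta$ is bounded by $\theta < \delta$ and has no largest element.
	So $\delta$ is neither a successor ordinal nor of cofinality $\omega$, and (2) applies.
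\end{proof}

Each club $D \subseteq \omega_1$ of limit ordinals gives rise to a coherent system as follows.
If $D \cap \ot(C_\delta)$ is cofinal in $\ot(C_\delta)$, let
$$
C^D_\delta := \{ C_\delta(i) : i \in D \cap \ot(C_\delta) \}.
$$
Otherwise $\cf(\delta) = \omega$, and we let $C^D_\delta$ be any cofinal subset of $\delta$ with order type $\omega$.
A member of $\lim(C^D_\delta)$ has the form $\theta = C_\delta(i)$ for some $i \in \lim(D)$, and then $C^D_\theta = C^D_\delta \cap \theta$.
So the sets $\mathcal C_\delta := \{ C^D_\delta \}$ form a coherent system.

We now define by recursion clubs $D_0 \supseteq D_1 \supseteq \cdots$ and structures $\A_1, \A_2, \ldots$, together with some auxiliary objects.
Suppose that $\A_n$ is given.
For $\gamma < \omega_2$ and $i < \omega_1$, let $\Sk_n(\gamma,i)$ be the Skolem hull of $i \cup \{ \gamma \}$ in $\A_n$.
For each $\gamma$, the set of $i$ with $\Sk_n(\gamma,i) \cap \omega_1 = i$ is club in $\omega_1$.
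Choose a club $D_n$ of limit ordinals, contained in $D_{n-1}$ if $n > 0$, such that for every $\gamma < \omega_2$,
$$
\Sk_n(\gamma,i) \cap \omega_1 = i \quad \text{for all large enough } i \in D_n. \eqno{(\dagger)}
$$

Let $T^n$ be the guided tree determined by $D_n$ and $\Gamma$, with coding $\pi_n$.
Write $b^n_\delta(u)$ for its node $b(C^{D_n}_\delta,u)$.
Fix $O_n \subseteq T^n$ as in Lemma \ref{open}.
For each $\delta \in \omega_2 \cap \cof(\omega_1)$, make the following choices.
\begin{itemize}
	\item $U_{n,\delta}$ is a countably infinite set of nodes $u$ of height less than $\delta$ such that $b^n_\delta(u) \notin O_n$.
	It exists because $T^n_\delta \setminus O_n$ is infinite.
	\item For $u \in U_{n,\delta}$, $a_{n,\delta,u}$ is an extension of $b^n_\delta(u)$ in $O_n$.
	\item $\eta_{n,\delta}$ is an ordinal as in Proposition \ref{sigma} for the function
	$$
	\{ (\pi_n(u), \pi_n(a_{n,\delta,u})) : u \in U_{n,\delta} \}.
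	$$
	\item $h_n(\delta) < \omega_2$ is greater than $\eta_{n,\delta}$ and greater than the height of each $a_{n,\delta,u}$.
\end{itemize}
Let $h_n$ be zero on the rest of $\omega_2$.
Finally, let $\A_{n+1}$ be the expansion of $\A_n$ by constants for $D_n$, its coherent system, $T^n$, $\pi_n$, $O_n$,
the map $(\delta,u) \mapsto b^n_\delta(u)$, and the four families just chosen.
This finishes the recursion.

The next lemma is the heart of the proof.
It produces an ordinal $\delta_2$ whose branches follow those of a smaller ordinal $\delta_1$ up to some point,
and which at the very next step has enough information to steer one of them into $O_n$.

\begin{lemma}\label{twins}
	There exist $n < \omega$, consecutive members $i < j$ of $D_n$, countable elementary substructures $M_1$ and $M_2$ of $\A_{n+1}$,
	and ordinals $\delta_1 < \delta_2 < \omega_2$ of cofinality $\omega_1$, satisfying:
	\begin{enumerate}
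		\item $M_1 \cap \omega_1 = M_2 \cap \omega_1 = i$;
		\item $\delta_1 \in M_1$, $\delta_2 \in M_2$, and $M_1 \cap \delta_1 = M_2 \cap \delta_2$;
		\item $\eta_{n,\delta_1}$ and $h_n(\delta_1)$ belong to $X_\beta$, where $\beta := C_{\delta_2}(j)$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $D := \bigcap_n D_n$.
	Let $S$ be the set of ordinals in $\omega_2 \cap \cof(\omega)$ which are closed under every $h_n$.
	For each $\gamma \in S$ there is $\tau \in D$ such that $\ot(C_\gamma) < \tau$ and, for every $n$,
	the equation in $(\dagger)$ holds for all $i \in D_n \setminus \tau$.
	Since $|S| = \omega_2$, we can fix a single $\tau$ which works for all $\gamma$ in a set $S' \subseteq S$ of size $\omega_2$.

	Choose $\gamma^* \in S'$ such that $S' \cap \gamma^*$ is uncountable, and then choose $\gamma \in S' \cap \gamma^*$ outside of $e_{\gamma^*}[\tau]$.
	Let $\nu$ be least such that $e_{\gamma^*}(\nu) = \gamma$.
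	Then $\tau \le \nu$.
	Define $i := \max(D \cap (\nu+1))$, so that $\tau \le i \le \nu$.
	The ordinals $\max(D_n \cap (\nu+1))$ are non-increasing in $n$.
	Their eventual value lies in $D$, and hence equals $i$.
	Fix $n$ with $\max(D_n \cap (\nu+1)) = i$, and let $j$ be the next member of $D_n$ after $i$.
	Then $\nu < j$.

	Define
	$$
	N := \Sk_{n+1}(\gamma,i), \qquad N^* := \Sk_{n+1}(\gamma^*,i), \qquad P := \Sk_n(\gamma^*,j).
	$$
	By the choice of $\tau$, we have $N \cap \omega_1 = N^* \cap \omega_1 = i$ and $P \cap \omega_1 = j$.
	Since $\nu < j$, $\gamma \in P$.
	So by Lemma \ref{models}(1),
	$$
	(N \cap (\gamma+1)) \cup (N^* \cap (\gamma^*+1)) = e_\gamma[i] \cup e_{\gamma^*}[i] \subseteq P. \eqno{(\ddagger)}
	$$
	Since $i \le \nu$, $\gamma \notin e_{\gamma^*}[i]$.
	By Lemma \ref{models}(1) again, it follows that $\gamma \notin N^*$ and $\gamma^* \notin N$.
	Moreover, $\gamma$ is not a limit point of $N^* \cap \omega_2$, by Lemma \ref{models}(3) and the fact that $\ot(C_\gamma) < i$.
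	On the other hand, $N \cap \gamma$ is cofinal in $\gamma$, because $\cf(\gamma) = \omega$.
	Thus the least ordinal in $N \setminus N^*$ is less than $\gamma$, and the least ordinal in $N^* \setminus N$ is at most $\gamma^*$.

	Let $\delta_1 < \delta_2$ be these two ordinals in increasing order, and for $l = 1,2$ let $M_l$ be
	whichever of $N$ and $N^*$ contains $\delta_l$.
	Then $\delta_1 < \gamma$, and $\delta_2 \in P$ by $(\ddagger)$.
	By Lemma \ref{models}(1), the set $R := M_1 \cap M_2 \cap \omega_2$ is an initial segment of both $M_1 \cap \omega_2$ and $M_2 \cap \omega_2$.
	Hence $R = M_1 \cap \delta_1 = M_2 \cap \delta_2$.
	So (1) and (2) hold.

	Next we check the cofinalities.
	The set $R$ has no largest element, and $\theta := \sup(R)$ satisfies $\theta \le \delta_1 < \delta_2$.
	So $\theta \notin M_2$, and Lemma \ref{models}(3) shows that $\cf(\delta_2) = \omega_1$ and $\ot(C_\theta) = i$.
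	As $i \notin M_1$, it follows that $\theta \notin M_1$.
	Therefore $\theta < \delta_1$, and $\cf(\delta_1) = \omega_1$ by Lemma \ref{models}(3) applied to $M_1$.

	It remains to prove (3).
	Both $M_1$ and $M_2$ contain $h_n$, so $R$ is closed under $h_n$.
	Since $R = M_2 \cap \delta_2$, the elementarity of $M_2$ implies that $\delta_2$ is closed under $h_n$.
	The ordinal $\gamma$ is closed under $h_n$ as well.
	Consequently,
	$$
	\eta_{n,\delta_1} < h_n(\delta_1) < \min \{ \gamma, \delta_2 \}.
	$$
	The ordinals $\eta_{n,\delta_1}$ and $h_n(\delta_1)$ are in $M_1$, and $M_1 \cap \gamma \subseteq P$ by $(\ddagger)$.
	So they are in $P \cap \delta_2$.
	By Lemma \ref{models}(2) applied to $P$, this set is equal to $X_\beta$.
\end{proof}

We are ready to finish.
Fix objects as in Lemma \ref{twins}.
Let $R := M_1 \cap \delta_1 = M_2 \cap \delta_2$ and $\theta := \sup(R)$.
By Lemma \ref{models}(2), $\theta = C_{\delta_1}(i) = C_{\delta_2}(i)$.
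Since $D_n \in M_1$, $i$ is a limit point of $D_n$.
Hence $\theta$ is a limit point of both $C^{D_n}_{\delta_1}$ and $C^{D_n}_{\delta_2}$, and these clubs agree below $\theta$.
The next member of $C^{D_n}_{\delta_2}$ after $\theta$ is $\beta$.

As $\eta_{n,\delta_1} \in X_\beta$, there is $u \in U_{n,\delta_1}$ such that
$$
\Gamma(\beta,\pi_n(u)) = \sigma_{X_\beta}(\pi_n(u)) = \pi_n(a), \quad \text{where } a := a_{n,\delta_1,u}.
$$
Also $\hgt(a) < h_n(\delta_1) < \beta$.
The set $U_{n,\delta_1}$ is a countable member of $M_1$, so $u \in M_1$ and $\hgt(u) \in R$.
The code of $u$ is $\omega_1 \cdot \hgt(u) + x$ for some $x < i$, and therefore $u \in M_2$.
It follows that the node $s := b^n_{\delta_2}(u)$ is in $M_2$.

By Lemma \ref{branches}(1), $s \restrict \theta = b^n_{\delta_1}(u) \restrict \theta$.
Since $b^n_{\delta_1}(u)$ is not in $O_n$ and is extended by $a$, the node $s \restrict \theta$ is not in $O_n$ and is extended by $a$.
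By Lemma \ref{branches}(2), $a \subseteq s$.
Thus $s$ has a proper initial segment in $O_n$.
By the elementarity of $M_2$, there is $\alpha \in M_2 \cap \delta_2 = R$ such that $s \restrict \alpha \in O_n$.
But $\alpha < \theta$, so $s \restrict \theta \in O_n$.
This contradiction proves Theorem \ref{main}.

\section{Consistency strength and large continuum}

Combining the two theorems with the facts about $L$ recalled in the introduction, we obtain the following lower bounds.

\begin{corollary}\label{lower}
	Assume the $\omega_2$-Suslin hypothesis.
	\begin{enumerate}
		\item If $\non \le \omega_2$, and in particular if $2^\omega \le \omega_2$, then $\omega_2$ is Mahlo in $L$.
		\item If $\bb = \omega_2$, then $\omega_2$ is weakly compact in $L$.
	\end{enumerate}
\end{corollary}

The second bound is optimal.

\begin{corollary}
	The $\omega_2$-Suslin hypothesis together with $\bb = \omega_2$ is equiconsistent with the existence of a weakly compact cardinal.
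\end{corollary}

\begin{proof}
	One direction is Corollary \ref{lower}(2).
	For the other, Mitchell's model \cite{mitchell} built from a weakly compact cardinal satisfies
	$2^{\omega_1} = \omega_2$ and has no $\omega_2$-Aronszajn trees.
\end{proof}

Neither theorem puts an upper bound on the continuum.
The first of the next two corollaries assumes nothing about cardinal arithmetic in the ground model.

\begin{corollary}
	Assume that $\omega_2$ is not Mahlo in $L$.
	Then for every $\mu \ge \omega_1$, $\add(\omega,\mu)$ forces that there exists an $\omega_2$-Suslin tree.
\end{corollary}

\begin{proof}
	The forcing preserves cardinals, so $\Box_{\omega_1}$ holds in the extension.
	Any $\omega_1$ of the Cohen reals form a non-meager set there.
	Now apply Theorem \ref{main}.
\end{proof}

\begin{corollary}
	Assume that $2^{\omega_1} = \omega_2$ and that $\omega_2$ is not weakly compact in $L$.
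	Then there exists an $\omega_2$-Suslin tree in every c.c.c.\ forcing extension.
\end{corollary}

\begin{proof}
	In a c.c.c.\ extension, every function from $\omega_1$ to $\omega_1$ is dominated by a function in the ground model.
	So $\bb = \omega_2$ holds there, and Corollary \ref{lower}(2) applies.
\end{proof}

The model of \cite[Section 2]{GK}, built from a Mahlo cardinal which is not weakly compact in $L$, satisfies the
hypotheses of the last corollary.
The models of \cite[Section 3]{GK} are obtained from it by adding Cohen reals.
So all of these models contain an $\omega_2$-Suslin tree, and not just an $\omega_2$-Aronszajn tree.

We close with what is left open.
If the $\omega_2$-Suslin hypothesis can be forced without large cardinals, then the resulting model must satisfy
both $\non \ge \omega_3$ and $\bb \ge \omega_3$.
We do not know whether such a model exists.
The assumption $\non \le \omega_2$ enters our proof only through Proposition \ref{sigma}, where it is used to pick the right node
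from among countably many candidates.
We also do not know whether Mahlo can be improved to weakly compact in Corollary \ref{lower}(1).

\end{document}
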